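\documentclass[10pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,fullpage}
\numberwithin{equation}{section}
\newtheorem{thmA}{Theorem}
\renewcommand{\thethmA}{\Alph{thmA}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\newtheorem*{rems}{Remarks}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\Ph}{\vec{\Phi}}
\newcommand{\Hv}{\vec{H}}
\newcommand{\Pd}{\vec{P}}
\newcommand{\II}{\vec{\mathbb{I}}}
\newcommand{\Lin}{\mathscr{L}}
\newcommand{\Tt}{\mathscr{T}}
\newcommand{\Res}{\mathscr{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ord}{\operatorname{ord}}
\renewcommand{\Re}{\operatorname{Re}}
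\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title{Discreteness of the Willmore Spectrum in Fixed Genus}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove in every codimension that closed Willmore surfaces of given genus and bounded energy fall into finitely many deformation classes. Hence the critical values of the Willmore energy on the immersions of a given closed surface form a closed discrete set. Nothing is assumed on the conformal classes, the Morse index or the bubbles.
\end{abstract}

\tableofcontents

\section{Introduction}

This article shows that the critical values of the Willmore energy $W(\Ph)=\int_\Sigma|\Hv|^2d\mathrm{vol}_g$ cannot accumulate while the topology of $\Sigma$ stays fixed. We deduce this from a finiteness result for the critical points themselves.

\begin{thmA}\label{A}
Let $n\geq3$, let $\Sigma$ be a closed connected orientable surface and let $W_0<\infty$. There exist finitely many Willmore immersions $\Sigma\to\R^n$ such that every Willmore immersion $\Ph:\Sigma\to\R^n$ with $W(\Ph)\leq W_0$ is joined to one of them, after reparametrisation, by a $C^\infty$-continuous path of Willmore immersions.
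\end{thmA}

Chill, Fa\v{s}angov\'a and Sch\"atzle \cite{CFS}, following Simon \cite{Simon}, proved a \L ojasiewicz inequality near each closed Willmore immersion. It implies that $W$ is locally constant on the space of Willmore immersions, so it gives finiteness of the set of energies wherever this space is compact modulo M\"obius transformations. The earlier results known to us rest on such a compactness theorem or on a classification in genus $0$. The main ones are listed below, where $\delta>0$ and $\omega_g^n$ is the Douglas-type threshold used in \cite{BR}.

\begin{center}
\begin{tabular}{|l|c|c|l|}
\hline
Surfaces & $n$ & Energy & Reason\\
\hline
Spheres & $3,4$ & arbitrary & $W\in4\pi\N$ \cite{Bryant,Montiel}\\
Tori & $3$ & $\leq8\pi-\delta$ & compactness \cite{KS}\\
Genus $g$ & any & $\leq\min\{8\pi,\omega_g^n\}-\delta$ & compactness \cite{BR}\\
Genus $g$, bounded conformal class & $3$ & $\leq12\pi-\delta$ & compactness \cite{LR}\\
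Tori, bounded conformal class & $3$ & $\leq12\pi$ & compactness \cite{Marque}\\
\hline
\end{tabular}
\end{center}

Compactness fails at higher energy \cite{Marque}. The quantization theorems of \cite{BR,LR,LYZ} then compute the \emph{limit} of $W(\Ph_k)$ along a degenerating sequence, but they allow $W(\Ph_k)$ to take infinitely many values. Theorem \ref{A} excludes this.

\begin{thmA}\label{B}
Let $n\geq3$ and let $\Sigma$ be a closed connected surface, orientable or not. The set
\[
\{W(\Ph):\ \Ph:\Sigma\to\R^n\ \text{is a Willmore immersion}\}
\]
meets every bounded interval in a finite set. Equivalently, if Willmore immersions of $\Sigma$ satisfy $W(\Ph_k)\to\beta<\infty$, then $W(\Ph_k)=\beta$ for all large $k$.
\end{thmA}

\begin{proof}
By \cite{CFS}, the energy is constant along the paths of Theorem \ref{A}. If $\Sigma$ is not orientable, pass to the orientation cover, which doubles the energy.
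\end{proof}

\begin{rems}
(1) The topology has to be fixed. The Lawson surfaces $\xi_{g,1}$ have energy less than $8\pi$ \cite{Kusner}, and their energies tend to $8\pi$ \cite{KLS}. We give no effective bound on the number of classes. Branched surfaces may appear as limits in the proof, but the theorems concern immersions.

(2) Part of the proof resembles an argument of Michelat and Rivi\`ere \cite{MR}. They first improve the no-neck energy property. They then write a quantity attached to the neck as a holomorphic function plus a small error, and use a Schwarz lemma to force a coefficient, the second residue, to vanish. Our Schwarz estimates have the complexified \emph{length} of the neck as holomorphic variable, and hold to all orders (Lemma \ref{schwarz} and Step 3 in Section \ref{sec5}). No theorem of \cite{MR} is used. The role of the residues and of the slowly turning tangent plane in a degenerating neck was identified in \cite{LR,LYZ}.

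(3) For harmonic spheres in analytic targets, the analogous question goes back to Simon and Lin. See Rupflin \cite{Rupflin} for the first bubbling level, and Waldron and Yin \cite{WY} for low-energy Yang--Mills connections.

(4) A neck behaves like the passage of an orbit near a resonant saddle, and we parametrise it by a boundary value problem as Shilnikov did \cite{Sh}. Quasi-analyticity through the Phragm\'en--Lindel\"of principle is Ilyashenko's idea \cite{Il}. The closest published relative of Section \ref{sec5} that we know is \cite{KRS}, which treats expansions without logarithms; see also the preprints \cite{Mourtada,OAI} on limit cycles. We also borrow Weierstrass elimination from \cite{DvdD} and the use of manifolds of minimal dimension from \cite{Wilkie}. The finiteness statement that we need is proved in full.
\end{rems}

\section{The bubble-neck decomposition}

For a map $\Ph$ from a Riemann surface to $\R^n$ with $d\Ph\neq0$, define in a local coordinate
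\[
\rho=\langle\Ph_z,\Ph_{\bar z}\rangle,\qquad \Hv=\rho^{-1}\Ph_{z\bar z},\qquad \vec h=\Ph_{zz}-\rho^{-1}\rho_z\Ph_z,
\]
where the scalar product is extended bilinearly. If $\Ph$ is conformal, its metric is $e^{2\lambda}|dz|^2$ with $e^{2\lambda}=2\rho$, the vector $\Hv$ is the mean curvature, and $\vec h=\II(\partial_z,\partial_z)$. By Rivi\`ere's conservative formulation \cite{Riv}, $\Ph$ is then Willmore if and only if
\begin{equation}\label{EL}
\Re\,\partial_{\bar z}\Big(\Hv_z+|\Hv|^2\Ph_z+2\rho^{-1}\langle\Hv,\vec h\rangle\Ph_{\bar z}\Big)=0 .
\end{equation}
We also use \eqref{EL} for non-conformal maps. It is independent of the coordinate, and it is an elliptic system with principal part $\rho^{-1}\Ph_{zz\bar z\bar z}$ and rational nonlinearity.

Similarities of $\R^n$ are taken orientation preserving. On a cylinder we write $w=s+i\theta$, and for $d\geq1$ we set
\[
\Pd_d=(\Re e^{dw},\Im e^{dw},0,\dots,0).
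\]
We rely on two known estimates.
\begin{enumerate}
\item[(E1)] For conformal immersions of closed surfaces of fixed genus and bounded energy, $\nabla\lambda$ is bounded in $L^{2,\infty}$ in the discs and planar annuli of a thick-thin atlas, even when the conformal class degenerates \cite{LRGreen}.
\item[(E2)] On a disc where $\nabla\lambda$ is bounded in $L^{2,\infty}$ and $\int|\II|^2d\mathrm{vol}_g$ is small, all derivatives of $\lambda$ are bounded in the interior. There $e^\lambda|\II|$, together with its analogues for all derivatives of $\II$, is bounded by $C(\int|\II|^2d\mathrm{vol}_g)^{1/2}$ \cite{Helein,Riv}.
\end{enumerate}
They give the usual decomposition (see \cite{BR,CL,LR}), which we record in the following form.

\begin{prop}\label{decomp}
Let $\Ph_k:\Sigma\to\R^n$ be Willmore immersions with $W(\Ph_k)\leq W_0$, and let $\eps>0$. After extraction of a subsequence, there are a compact surface $S$, possibly disconnected, with $2m$ boundary collars, and complex structures $J_y$ on $S$ with the following properties. The $J_y$ depend analytically on a finite-dimensional parameter $y$ and are standard on the collars. Let $\Sigma(y,L)$ be obtained from $(S,J_y)$ and the cylinders $Z_j=[-L_j,L_j]\times S^1$, $1\leq j\leq m$, by identifying the parts $|s|\geq L_j-2$ with the collars. Then $\Ph_k$ is, after reparametrisation, conformal on $\Sigma(y_k,L_k)$, where $y_k\to0$ and $L_{k,j}\to\infty$. Moreover:
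\begin{enumerate}
\item[(i)] On each component of $S$, extended by any bounded part of the adjacent cylinders, $\Ph_k$ converges smoothly to an immersion after composition with similarities.
\item[(ii)] There are integers $1\leq d_j\leq d(n,\Sigma,W_0)$ such that on every segment of length $10$ of $Z_j$, translated to $[0,10]\times S^1$, the map $\Ph_k$ is $\eps$-close in $C^6$ to $\Pd_{d_j}$ up to a similarity.
\end{enumerate}
\end{prop}

\begin{proof}
By Gauss--Bonnet, $\int|\II_k|^2d\mathrm{vol}_{g_k}$ is bounded. Fix a small $\eps_1>0$ and take a Deligne--Mumford limit of the domains with marked points. The bubble extraction of the cited papers adds marked points whenever an amount $\eps_1$ of this integral concentrates at a point or remains on a unit segment deep in a neck. It stops after finitely many steps. As (E1) is scale invariant, (E2) gives (i).

Near the nodal limit, use plumbing coordinates \cite{HK}. They consist of Beltrami differentials supported away from the nodes, and a length and a twist for each node. We absorb the twists into $J_y$.

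If $\eps_1\to0$, segments far from the ends of the necks subconverge, up to similarities, to conformal immersions of $\R\times S^1$ into a plane with $|\nabla\lambda|\leq C(n,\Sigma,W_0)$. For such a limit $\lambda$ is harmonic, so its complex derivative is $ce^{dw}$ with $d\in\Z$ bounded. The period vanishes, so $d\neq0$. Choose $\eps_1$ small and move a bounded part of each neck into $S$. By continuity $d$ is constant along each neck, and $w\mapsto-w$ makes it positive if necessary.
\end{proof}

\section{Exponential decay in neck regions}

A neck need not separate $\Sigma$, so its residues need not vanish. We show that the residue of dilations has a sign up to exponentially small errors, and that it is balanced.

Call an immersed annulus \emph{$\eps$-conical} of degree $d$ if $t=\log|\Ph|$ fibres it over an interval $[a,b]$ and if, over each subinterval of length $2$ and after a rotation,
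\begin{equation}\label{graph}
\Ph=e^t\,\frac{(\cos\theta,\sin\theta,u(t,\theta))}{\sqrt{1+|u|^2}},\qquad\theta\in\R/2\pi d\Z,\qquad\|u\|_{C^5}\leq\eps .
\end{equation}
Let $E(t)$ be the maximum of $|\Ph^\perp|/|\Ph|+|\Ph||\II|$ on the fibre over $t$. Let $\chi$ be smooth, equal to $0$ near $a$ and to $1$ near $b$. We denote by $\Res$ the derivative of the energy of the annulus along the vector field $\chi(\log|x|)\,x$. For a Willmore annulus, $\Res$ does not depend on $\chi$. We write $\Res_-=\max\{-\Res,0\}$.

\begin{lemma}\label{cone}
There are $\eps_0,C>0$ depending on $n$ and $d$ such that every $\eps_0$-conical Willmore annulus satisfies, for $a+1\leq t\leq b-1$,
\[
|\Res|\leq C\sup_{[t-1,t+1]}E^2,\qquad E(t)\leq C\Big(e^{-\mathrm{dist}(t,\{a,b\})/2d}+\sqrt{\Res_-}\Big).
\]
\end{lemma}

\begin{proof}
In \eqref{graph}, the energy density is a smooth function of $(u,\nabla u,\nabla^2u)$, equal to
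\begin{equation}\label{quad}
\tfrac14|u_{tt}+2u_t+u+u_{\theta\theta}|^2
\end{equation}
up to cubic terms. The deformation which defines $\Res$ reparametrises $t$. Hence $\Res$ equals the corresponding variation of the integral of \eqref{quad}, up to $O(\|u\|_{C^2}^3)$.

Up to $O(\|u\|_{C^2}^2)$, the quantity $E$ is comparable to $\max_\theta(|u_t|+|\nabla u_t|+|u_{\theta\theta}+u|)$. Choose the rotation so that $u=u_\theta=0$ at one point. Integrating in $\theta$ and then in $t$, we get $\|u\|_{C^2}\leq C_T\sup E$ on an interval of any fixed length $T$, once $\eps$ is small. This proves the first inequality.

Suppose that the second one fails along a sequence with $\eps_i\to0$ and $C_i\to\infty$. Dilate so that the ratio of its two sides is maximal at $t=0$. The ends then go to infinity, and
\[
E_i(t)\leq E_i(0)e^{|t|/2d},\qquad(\Res_i)_-=o(E_i(0)^2).
\]
By Schauder estimates, $u_i/E_i(0)$ subconverges in $C^2_{\rm loc}$ to a solution of
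\[
\big((\partial_t^2+\partial_\theta^2+1)^2-4\partial_t^2\big)v=0,\qquad|v_t|\leq Ce^{|t|/2d},
\]
for which $|v_t|+|v_{\theta\theta}+v|$ is not identically zero. The exponents of the mode $e^{ij\theta/d}$ are $\pm1\pm j/d$. The growth bound therefore forces
\[
v=(a_1+tb_1)\cos\theta+(a_2+tb_2)\sin\theta,\qquad b=(b_1,b_2)\neq0 .
\]
For this $v$, the variation of the integral of \eqref{quad} is
\[
\frac{\pi d}{4}|b|^2\int(-4\chi''-8\chi'+4\chi')\,dt=-\pi d\,|b|^2 .
\]
Thus $\Res_i/E_i(0)^2$ has a negative limit, a contradiction.
\end{proof}

On a neck of degree $d$, let $\vec\psi=\Ph-\Pd_d$ and introduce the $\C^{8n}$-valued function
\begin{equation}\label{V}
V(\Ph)=\Big(e^{-ds}\big(\vec\psi,\vec\psi_w,\vec\psi_{\bar w},\vec\psi_{ww},\vec\psi_{\bar w\bar w}\big),\ e^{ds}\big(\Hv,\Hv_w,\Hv_{\bar w}\big)\Big).
\end{equation}
Its first block is denoted by $V^1=e^{-ds}\vec\psi$.

\begin{theorem}\label{decay}
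Let $\eps$ be small enough in Proposition \ref{decomp}. There are $C,\kappa>0$ and similarities $T_{k,j}$ such that
\[
\|V(T_{k,j}\Ph_k)(s,\cdot)\|_{C^1(S^1)}\leq Ce^{-\kappa(L_{k,j}-|s|)}\qquad\text{on }Z_j .
\]
\end{theorem}

\begin{proof}
We drop the index $k$; constants are independent of it.

\textbf{Step 1. The residues are exponentially small.} The \emph{height} of a component of $S$ is the logarithm of the diameter of its image. By (ii), the scale grows geometrically along $Z_j$, at a rate close to $d_j$. The centres of the models on consecutive segments differ by $C\eps$ times the scale. Summing a geometric series, we see that $Z_j$, without bounded parts at its ends, is $\eps_0$-conical about the centre of its small end. Take this centre as origin.

The heights of the components at the two ends of $Z_j$ differ by at least $L_j$, and $S$ has a fixed number of components. Hence some interval $(\alpha,\beta)$ between these two heights, with $\beta-\alpha\geq cL_j$, contains no height at all. Form the union of the components of height at most $\alpha$ and of the necks joining two of them. Let $S'$ be the connected component of this union which contains the small end of $Z_j$. Then $\Ph(S')\subset B(0,Ce^\alpha)$.

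Every neck $Z_i$ leaving $S'$ ends at height at least $\beta$. It is therefore $\eps_0$-conical, about the same origin, over $[\alpha+C,\beta-C]$. Let $\Res_i$ be its residue. Consider the variation of $\Sigma$ which dilates $S'$, is cut off in these necks, and vanishes elsewhere. As $W$ is scale invariant and $\Ph$ is critical,
\[
\sum_i\Res_i=0 .
\]
If $\Res_i\geq0$, Lemma \ref{cone} at the middle of $(\alpha,\beta)$ gives $\Res_i\leq Ce^{-c(\beta-\alpha)}$. By the identity above, the negative residues obey the same bound. So $|\Res_j|\leq Ce^{-cL_j}$. Lemma \ref{cone} on the whole of $Z_j$ now yields, for some $0<\kappa\leq1/4$,
\[
e^\lambda|\II|\leq C\omega,\qquad\omega(s)=e^{-\kappa(L_j-|s|)} .
\]
By (E2), the derivatives of the curvature satisfy the same bound.

\textbf{Step 2. The parametrisation.} Put $d=d_j$, $\vec Y=e^{-dw}\Ph_w$ and $\nu=2\lambda_w-d$. Then $\nu$ is small by (ii), and
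\[
\vec Y_w=\nu\vec Y+O(\omega|\vec Y|),\qquad\vec Y_{\bar w}=O(\omega|\vec Y|),\qquad\nu_{\bar w}=O(\omega^2),
\]
the last by the Gauss equation. Since $\kappa<1$, Fourier expansion in $\theta$ and interior estimates show that $\nu$ differs from its mean $\nu_0(s)$ by $O(\omega)$. Thus $\vec Y_\theta=i\nu_0\vec Y+O(\omega|\vec Y|)$. Periodicity gives $e^{2\pi i\nu_0}=1+O(\omega)$, hence $\nu_0=O(\omega)$ and $|\nabla\vec Y|\leq C\omega|\vec Y|$.

The vector $\vec Y(0,0)$ is isotropic. After a rotation and a dilation it equals $\frac d2(1,-i,0,\dots,0)$, and then $|\nabla\vec\psi|\leq C\omega e^{ds}$. Translate so that $\vec\psi$ vanishes at a point of the small end. As $\kappa<d$, we get $|\vec\psi|\leq C\omega e^{ds}$. Higher derivatives are controlled by $\vec\psi_{w\bar w}=\rho\Hv$.
\end{proof}

From now on we decrease $\kappa$ so that $1/\kappa\in\N$.

\section{A Schwarz lemma in the length of the neck}

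Banach spaces are real and are complexified when needed.

\begin{defi}
A function $\varphi$ with values in a Banach space $B$ is a \emph{Dulac function} if there are a rational $\vartheta>0$, a constant $A$ and $B$-valued polynomials $P_\nu$ such that $\varphi$ extends holomorphically to the sector $\{\Re L>A,\ A|\Im L|<\Re L\}$ and satisfies there, for all $N\geq1$,
\begin{equation}\label{gevrey}
\|P_N(L)\|\leq(N+|L|)^{AN},\qquad\Big\|\varphi(L)-\sum_{1\leq\nu<N}e^{-\nu\vartheta L}P_\nu(L)\Big\|\leq(N+|L|)^{AN}e^{-N\vartheta\Re L}.
\end{equation}
\end{defi}

The series may diverge. By Cauchy's estimates, $\varphi'$ is again a Dulac function. So is $L\mapsto\varphi(L+\cdot)$, with values in the bounded holomorphic functions on the unit disc. For $A_0\geq10$, set
\[
\Omega=\{L\in\C:\ \Re L\geq A_0\log(2+|L|)\}.
\]

\begin{lemma}\label{schwarz}
Let $\vartheta>0$ be rational. Let $\varphi$ be a bounded holomorphic $B$-valued function on $\Omega$, real on the real axis. Assume that for all $\xi$ in a norming set of linear forms, $\xi\circ\varphi$ is a uniform limit on $\Omega$ of polynomials in $L$ and $e^{\pm\vartheta L}$. Then $\varphi$ has a limit $\varphi(\infty)$ along the real axis, and $\varphi-\varphi(\infty)$ is a Dulac function.
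\end{lemma}

\begin{proof}
First let $f=\sum_\nu e^{-\nu\vartheta L}P_\nu(L)$ be a finite scalar sum with $|f|\leq1$ on $\Omega$. Fix an integer $b\geq2\vartheta A_0$. For $R$ large, put
\[
\mu=e^{-\vartheta L}(L+R)^b,\qquad\Omega_R=\{\Re L>0,\ |\mu|\leq1\}\subset\Omega,
\]
and let $\|\cdot\|$ be the supremum on $\Omega_R$. Write $f=\sum\mu^\nu p_\nu$, with $p_\nu$ a Laurent polynomial in $L+R$. Each value in the punctured unit disc is taken by $\mu$ at arbitrarily large points of $\Omega_R$. As $f$ is bounded, no positive power of $L+R$ occurs. Letting $L\to+\infty$ then excludes $\nu<0$. So $p_\nu$ is a polynomial of degree at most $b\nu$ in $1/(L+R)$.

Let $f_\nu=\sum_{j\geq\nu}\mu^{j-\nu}p_j$, so that $f_\nu=p_\nu+\mu f_{\nu+1}$. These functions are bounded and $|\mu|=1$ on $\partial\Omega_R$. The maximum principle gives
\begin{equation}\label{s1}
\|f_{\nu+1}\|\leq\|f_\nu\|+\|p_\nu\| .
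\end{equation}
Choose $T=T(\vartheta)$ such that, for $R$ large, $\Omega_R+[0,\infty)\subset\Omega_R$ and $|\mu|\leq1/4$ on $\Omega_R+T$. Then $|p_\nu|\leq\frac54\|f_\nu\|+\frac14\|p_\nu\|$ on $\Omega_R+T$.

By \cite{Pom}, a polynomial $p$ of degree $D$ satisfies $\sup|p'|\leq2eD^2(\operatorname{diam}X)^{-1}\sup|p|$ on any plane continuum $X$. Apply this to the image of $\Omega_R\cup\{\infty\}$ under $1/(L+R)$, whose diameter is at least $1/2R$. We get $\|dp_\nu/dL\|\leq CN^2R^{-1}\|p_\nu\|$ for $\nu\leq N$. If $R=A_1N^2$ with $A_1$ large, translation by $T$ therefore changes $p_\nu$ by at most $\frac14\|p_\nu\|$. Hence $\|p_\nu\|\leq\frac52\|f_\nu\|$, and \eqref{s1} yields
\[
\|f_N\|\leq4^N,\qquad\|p_N\|\leq4^{N+1}.
\]
The second bound controls $P_N$ on the disc $|L-2R|\leq R$, and then everywhere because $\deg P_N\leq bN$. This is the first estimate of \eqref{gevrey}. The bound on $f_N$ is the second estimate, for $f-P_0$, on $\Omega_R$. On $\Omega\setminus\Omega_R$ we have $|\mu|>1$, and that estimate follows from the bounds on $f$ and on the $P_\nu$ after increasing $A$.

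These estimates are linear in $\sup|f|$, so they pass to uniform limits. We obtain an expansion of $\varphi$ in the space of bounded functions on the norming set, which contains $B$ as a closed subspace. By uniqueness of expansions in the quotient, the coefficients lie in $B$.
\end{proof}

Consider now $\Ph_{w\bar w}=\rho\Hv$, its first derivatives, and \eqref{EL}. Together with the definition \eqref{V}, they express either $\partial_w$ or $\partial_{\bar w}$ of each block of $V$ in terms of $V$. The linearisation at $\Pd_d$ is $\vec\psi_{w\bar w}=\frac{d^2}2e^{2ds}\Hv$, $\Hv_{w\bar w}=0$. By scale invariance we obtain a first order elliptic system
\begin{equation}\label{sys}
\partial_sV=\Lin V+Q(V),\qquad\Lin=iB_1\partial_\theta+B_0 .
\end{equation}
Here $B_1$ is diagonal with entries $\pm1$, and $B_0$ is constant and upper triangular with diagonal entries $\pm d$. The term $Q$ is a power series in $V$ starting in degree $2$, whose coefficients are trigonometric polynomials in $\theta$. It converges on a ball of the Wiener space $\mathscr W$ of absolutely convergent Fourier series. We call $V$ \emph{real} if it is fixed by the conjugation which also exchanges the indices $w$ and $\bar w$.

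On each Fourier mode, $\Lin$ is triangular with integer eigenvalues and bounded off-diagonal part. Its resolvent is thus uniformly bounded at distance $1/2$ from $\Z$. Let $\Pi_-,\Pi_0,\Pi_+$ be the projections onto the negative, zero and positive spectrum. Then $\Pi_0$ has finite rank, and on $\mathscr W$, for complex $s$,
\begin{equation}\label{semi}
\|e^{s\Lin}\Pi_\mp\|\leq C(1+|s|)^{8n}e^{-|\Re s|}\quad(\pm\Re s\geq0),\qquad\|e^{s\Lin}\Pi_0\|\leq C(1+|s|)^{8n}.
\end{equation}
Given $D\in\mathscr W$, we prescribe
\begin{equation}\label{bc}
\Pi_-V(-L)=\Pi_-D,\qquad\Pi_+V(L)=\Pi_+D,\qquad\Pi_0V(0)=e^{-\kappa L}\Pi_0D,
\end{equation}
and we use the weight $\varpi(s)=e^{-\kappa(\Re L-|\Re s|)/2}$.

\begin{prop}\label{neck}
For $\delta_0$ small, $\|D\|<\delta_0$ and $L$ real and large, the problem \eqref{sys}, \eqref{bc} has a solution with $\|V(s)\|\leq C\|D\|\varpi(s)$. Any solution bounded by $\delta_0\varpi$ coincides with it. It is continuous in $(D,L,s)$, and real if $D$ is. Define
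\[
\varphi(L):\ D\longmapsto\big(V^1(-L+\cdot),\,V^1(L-\cdot)\big)\in H^6([1,2]\times S^1)^2,
\]
an element of the Banach space of bounded holomorphic maps on $\{\|D\|<\delta_0\}$. Then $\varphi-\varphi(\infty)$ is a Dulac function.
\end{prop}

\begin{proof}
Choose $A_0$ so that $\varpi(0)(1+|L|)^{8n+1}\leq1$ on $\Omega$. For $L\in\Omega$, let $s$ run on the polygonal line with vertices $-L$, $-i\Im L$, $i\Im L$, $L$. On this line we solve
\begin{align*}
V(s)={}&e^{(s+L)\Lin}\Pi_-D+e^{(s-L)\Lin}\Pi_+D+e^{-\kappa L}e^{s\Lin}\Pi_0D\\
&+\int_{-L}^se^{(s-t)\Lin}\Pi_-Q(V)\,dt-\int_s^Le^{(s-t)\Lin}\Pi_+Q(V)\,dt+\int_0^se^{(s-t)\Lin}\Pi_0Q(V)\,dt .
\end{align*}
For real $L$ this is equivalent to \eqref{sys}, \eqref{bc}. By \eqref{semi}, the first line is bounded by $C\|D\|\varpi$.

Suppose that $\|Q(V)\|\leq\varpi^2$. The points $t$ on the same horizontal side as $s$ contribute at most $C\varpi(s)$ to the integrals. For $\Pi_0$ this uses that $\varpi$ increases exponentially from $t$ to $s$. For all other $t$ we have $|\Re(s-t)|\geq|\Re t|$, and even $\Re t=0$ in the last integral. They contribute at most $C(1+|L|)^{8n+1}\varpi(0)^2\leq C\varpi(s)$. As $Q$ is quadratic, the right-hand side is a contraction on a small ball for the norm $\sup\|V\|/\varpi$, uniformly in $L\in\Omega$. The fixed point is holomorphic and uniformly Lipschitz in $D$.

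Truncate the Fourier series of $D$ and the Taylor series of $Q$, and perform finitely many iterations. The result approximates $V$ uniformly in $L\in\Omega$ and $s$. Since the spectrum of $\Lin$ is integral, it is a polynomial in $s$, $L$, $e^{\pm s}$, $e^{\pm\kappa L}$ and $e^{\pm i\theta}$. This gives the continuity.

On the horizontal sides $V$ solves the elliptic system \eqref{sys}, so $\varphi$ is bounded on $\Omega$ by interior estimates. Evaluation at $D$, followed by integration against a smooth function, provides a norming set of forms. For each of them, $\xi\circ\varphi$ is a uniform limit of polynomials in $L$ and $e^{\pm\kappa L}$. So $\varphi$ is holomorphic and Lemma \ref{schwarz} applies.
\end{proof}

\section{Equations involving Dulac functions}\label{sec5}

This section uses no geometry, and its notation is independent of the rest. The variables are $(y,L)\in\R^a\times\R^m$, and $U_\delta=\{|y|<\delta,\ L_j>1/\delta\}$.

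\begin{defi}
A function is \emph{admissible} if it is a polynomial in $L$ with coefficients of the form $\Psi(y,\varphi_1(L_1),\dots,\varphi_m(L_m))$. Here each $\varphi_j$ is a tuple of Dulac functions, and $\Psi$ is an analytic germ at $0$ between Banach spaces.
\end{defi}

This class is stable under derivatives and continuous bilinear maps. When finitely many admissible functions are considered on $U_\delta$, we take $\delta$ so small that the arguments stay in half a ball on which $\Psi$ is bounded and holomorphic. We require this also for complex $|y|<2\delta$ and for $L_j$ in the sectors with $\Re L_j>1/2\delta$.

\begin{theorem}\label{finite}
Let $F$ be admissible, and let $p_k=(y_k,L_k)$ be zeros of $F$ with $y_k\to0$ and $L_{k,j}\to\infty$ for all $j$. For each small $\delta$, there is a connected analytic submanifold of $U_\delta\cap\{F=0\}$ which contains $p_k$ for infinitely many $k$.
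\end{theorem}

The $L_{k,j}$ may diverge at unrelated speeds. We shall remove the fastest ones and argue by induction on $m$.

\subsection{Points, manifolds and test curves}

Fix a free ultrafilter on $\N$. Limits and the words ``almost all $k$'' refer to it. Real sequences modulo equality for almost all $k$ form a real closed field $\R^*$. A \emph{point of type $m$} is a pair $p=(y,L)$ over $\R^*$ with $y$ infinitesimal and $L_1,\dots,L_m$ positive infinite. It is \emph{trivial} if $m=0$ and $y=0$. Any sequence in $U_\delta$ becomes a point of type at most $m$ by \emph{recentring}, that is, by subtracting their limits from $y$ and from the bounded $L_j$. Admissible functions remain admissible under this operation.

A \emph{basic manifold} is a set
\[
M=U_\delta\cap\{f_1=\dots=f_c=0,\ g_1>0,\dots,g_l>0\},
\]
where the $f_i,g_i$ are scalar and admissible, and one $g_i$ is the square of a $c\times c$ minor of $Df$. By Cramer's rule, $TM$ has a frame $X_i$ with admissible coefficients. A point $p\in M$ is \emph{generic} if every scalar admissible function vanishing at $p$ vanishes near $p_k$ in $M$ for almost all $k$.

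A property holds \emph{on strips} if, for each $R$, it holds on $\{\Re\tau>\tau_R,\ |\Im\tau|<R\}$ for some $\tau_R$. A \emph{strip field} is a differential field $\mathscr H\supset\R$ of real germs at $\tau=+\infty$ such that every $c\neq0$ in $\mathscr H$ is holomorphic and zero-free on strips, with $c'/c$ bounded on strips. Its elements are eventually monotone. If one of them is bounded, or tends to $0$, on the real axis, then it does so on strips. If $c=O(\tau)$, then $c'$ has a finite limit and is therefore bounded on strips.

A \emph{test curve} is a germ $\gamma(\tau)=(y(\tau),L(\tau))$, with $y\to0$ and $L_j\to\infty$, along which all scalar admissible functions belong to one strip field. We also require that $\max L_j$ be comparable to $\tau$ if $m\geq1$, and that $y$ be a convergent series in $e^{-\tau}$ if $m=0$. A point $p$ \emph{lies on} $\gamma$ if $p=\gamma(\tau)$ with $\tau$ infinite. Each scalar admissible function then has the same sign at $p$ as on the tail of $\gamma$.

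We shall change the parameter as follows. Let $\ell$ be one of the $y_i$, positive on $\gamma$, with $\ell L_j\to0$ for all $j$, and let $\lambda=1/\ell$. Then $\lambda/\tau\to\infty$, so $\lambda'\to\infty$. Since $\lambda''/\lambda'$ is bounded on strips, $\lambda$ is univalent on discs of fixed radius centred on the real axis. Their images contain discs of radius $c\lambda'$. Hence $\tau(\lambda)$ is holomorphic on strips, with bounded imaginary part and with derivative tending to $0$. In the parameter $\lambda$, the field $\mathscr H$ is still a strip field, and
\begin{equation}\label{slow}
c'/c\to0\quad\text{and}\quad|c|=e^{o(\Re\lambda)}\quad\text{on strips, for all }c\in\mathscr H\setminus\{0\}.
\end{equation}

\begin{prop}\label{ABC}
Let $p=(y,L)$ be a point of type $m$.
\begin{enumerate}
\item[(A)] $p$ is generic in some basic manifold.
\item[(B)] Let $\Lambda'$ be positive infinite with all $L_j/\Lambda'$ infinitesimal. There is a point $p'$ with $|p-p'|\leq e^{-c\Lambda'}$ for a real $c>0$, at which every scalar admissible function is either $0$ or of modulus $e^{o(\Lambda')}$.
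\item[(C)] If $p$ is non-trivial and belongs to a basic manifold of dimension at most $1$, then $p$ lies on a test curve.
\end{enumerate}
\end{prop}

For a basic manifold $M$ and a vector $v$ with $|v|<1/2$, put
\[
G=e^{v\cdot(y,L)}(\delta^2-|y|^2)\prod_ig_i\prod_j(L_j-1/\delta)e^{-L_j}.
\]
On $M$ we have $G\leq Cg_i$ and $G\leq Ce^{-L_j/4}$, and the sets $\{G\geq c\}$, $c>0$, are compact.

\begin{lemma}\label{connect}
Assume (C) for all types at most $m$, and let $M\subset\R^a\times\R^m$ be a basic manifold.
\begin{enumerate}
\item[(i)] $M$ has finitely many connected components.
\item[(ii)] Let $p\in M$, and let $\ell$ be one of the $y_i$, with $\ell>0$ and $d\ell\neq0$ on $M$. For almost every $v$, there are paths in $M$ from $p_k$ to points $p_k'$, along which $\ell$ is constant and $G>G(p_k)/2$, such that $p'$ lies on a test curve in $M$ after recentring.
\end{enumerate}
\end{lemma}

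\begin{proof}
A basic manifold of dimension $0$ is finite. Otherwise a sequence of distinct points would recentre to a non-trivial point, and (C) would give a non-constant curve in it. By Sard's theorem, $\log G$ is a Morse function on $M$ for almost every $v$. Its critical set is a basic manifold of dimension $0$, and it meets each component at a maximum. This proves (i).

Likewise, for almost every $v$, the set $\{dG\wedge d\ell=0\}\subset M$ is cut out transversally. It is thus a finite union of basic manifolds of dimension $1$. Let $p_k'$ maximise $G$ on the component of $p_k$ in $\{\ell=\ell(p_k),\ G>G(p_k)/2\}$. Then $p'$ belongs to that set. It is non-trivial because $\ell(p')$ is a non-zero infinitesimal. Now apply (C).
\end{proof}

\begin{proof}[Proof of Theorem \ref{finite}, given Proposition \ref{ABC}]
Let $p=(p_k)$ be generic in $M\subset U_\delta$. By Lemma \ref{connect}, one component of $M$ contains almost all $p_k$. For every linear form $\xi$, the analytic function $\xi\circ F$ vanishes on an open part of this component, hence on all of it.
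\end{proof}

\subsection{Proof of Proposition \ref{ABC}}

For $m=0$, (C) is the Puiseux parametrisation of semianalytic curves. Statements (A) and (B) follow from the arguments of Step 6 below, with $\K=\R$, $\Tt_e=\R\{\zeta\}$, $\zeta=y$ and the classical Weierstrass theorems. So let $m\geq1$, and assume the proposition for smaller types.

\medskip\noindent\textbf{Step 1. Slow variables.} Let $\Lambda=\max L_j$ and $\omega_j=\lim L_j/\Lambda$. Reorder so that $L_1=\Lambda$ and $\omega=(\omega_1,\dots,\omega_r)$ is a $\Q$-basis of the span of the $\omega_j$. Write $\lambda=(L_1,\dots,L_r)$ and
\[
L_j=a_j\cdot\lambda+L_j',\qquad a_j\in\Q^r,\quad L_j'=o(\Lambda)\qquad(j>r).
\]
We introduce new coordinates. The infinitesimal ones are $y$, the $\ell_i=1/\lambda_i$, and $L_j'-\lim L_j'$ when $L'_j$ is finite. The infinite ones are the remaining $|L_j'|$. In these coordinates $p$ becomes a point $q$ of type at most $m-r$. Admissible functions of the new coordinates are called \emph{slow}.

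Apply (B) to $q$ and $\Lambda$. We obtain a point $q^0$, which we denote by $p^0$ in the old coordinates, with $|p-p^0|\leq e^{-c\Lambda}$. By (A), $q^0$ is generic in a basic manifold $M'$.

A \emph{germ} now means a sequence of analytic germs on $M'$ at the points $q^0_k$, modulo equality for almost all $k$. By genericity, the scalar slow functions generate a field $\F_0$ of germs. Let $\F$ be the field of germs algebraic over $\F_0$. By the implicit function theorem, evaluation at $q^0$ identifies $\F$ with the real closure of $\F_0$ in $\R^*$. This field is stable under the frame of $M'$, and its non-zero elements have modulus $e^{o(\Lambda)}$.

\medskip\noindent\textbf{Step 2. Terms.} For $\alpha\in\Q^r$, put $x^\alpha=e^{-\alpha\cdot\lambda}$ and call $\alpha\cdot\omega$ its order. Distinct monomials have distinct orders. We define recursively Banach-valued germs $t$, called \emph{terms}. Each comes with a formal series $\hat t=\sum b_\alpha x^\alpha$, whose coefficients are $\F$-linear combinations of slow functions. We let $\ord t$ be the least order of a monomial with non-zero coefficient, and $\ord t=\infty$ if $\hat t=0$.
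\begin{enumerate}
\item[(1)] Slow functions, elements of $\F$ (called \emph{constants}) and the $x^\alpha$ are terms. So is $\varphi(L_j)$ if $\varphi$ is a Dulac function and $\omega_j>0$, with the series given by \eqref{gevrey}.
\item[(2)] Sums and continuous bilinear images of terms are terms.
\item[(3)] Let $b$ be a tuple of infinitesimal slow coordinates and of Dulac functions of infinite slow coordinates. If $\ord t>0$ and $\Psi$ is an analytic germ at $0$, then $\Psi(b,t)$ is a term. Its series is obtained by Taylor expansion in $t$.
\end{enumerate}
Step 3 shows inductively that $t$ is small in (3), so that the composition is defined. Each series has finitely many monomials below any given order. The derivative of a term along the frame of $M'$ is a term, with the differentiated series, so differentiation does not lower the order. If $f$ is admissible and $\ord z>0$, then $f(p^0+z)$ is a term, as one sees using the Dulac functions $\varphi(L+\cdot)$.

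Finitely many terms involve finitely many constants. Each of these is a real number, a real number plus $\theta$, or $1/\theta$, where $\theta\in\F$ is a non-zero infinitesimal. Append these $\theta$ to the coordinates and their minimal polynomials to the equations of $M'$, and impose $\theta^2>0$ and $\ell_i>0$. We obtain a basic manifold $\widetilde M$ of the same type, locally isomorphic to $M'$, whose defining functions have their germs in $\F$. By Lemma \ref{connect}, one component $U$ of $\widetilde M$ contains almost all $q^0_k$.

All coefficients of the series of our terms are analytic on $U$. Hence such a coefficient is the zero germ if and only if it vanishes on $U$. This holds as soon as its images under a separating family of linear forms are zero in $\F$.

\medskip\noindent\textbf{Step 3. The Schwarz estimate.} Consider a point of $U$, or of the holomorphic continuation of an analytic arc of $U$ within the complex domain fixed at the start of this section. Put $T=\Re\lambda_1$. Call the point \emph{$\eps$-good} if $T>T_0(\eps)$ and
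\[
|\lambda_i-\omega_iT|<\eps T,\qquad|L_j'|<\eps T,\qquad|c|<e^{\eps T}\quad\text{for the constants $c$ involved}.
\]
Let $t$ be a term and $\beta<\ord t$. We claim that, for $\eps$ small and $T_0$ large, $t$ is defined at $\eps$-good points and satisfies there
\begin{equation}\label{est}
\|t\|\leq e^{-\beta T},\qquad\text{and}\qquad\|t\|\leq\exp(-e^{\eps T})\quad\text{if }\hat t=0 .
\end{equation}

Fix such a point and let $N=\lceil e^{\eps T}\rceil$. Define a function $t_N$ of a new complex variable $\sigma$ by making the substitutions
\[
x^\alpha\mapsto x^\alpha e^{-(\alpha\cdot\omega)(\sigma-T)},\qquad\varphi(L_j)\mapsto\sum_{1\leq\nu<N}e^{-\nu\vartheta(L_j+\omega_j(\sigma-T))}P_\nu(L_j)
\]
in the construction of $t$. We show by induction on this construction that for each $0<\eta<1$ and $\beta<\ord t$, the following hold when $\eps$ is small. The constants $c,C>0$ depend only on $t$.
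\begin{enumerate}
\item[(a)] For $\Re\sigma$ large, $t_N$ is an absolutely convergent series in real powers of $e^{-\sigma}$. Below the order $cN-C$, it agrees with the series obtained from $\hat t$ by the first substitution.
\item[(b)] On $\Re\sigma\geq\eta T$, the function $t_N$ is holomorphic and $\|t_N(\sigma)\|\leq e^{-\beta\Re\sigma}$.
\item[(c)] $t$ is defined at the point, and $\|t-t_N(T)\|\leq e^{-cNT}$.
\end{enumerate}

Statement (a) is clear for (1) and is preserved by (2) and (3). Here we use that the coefficients which are zero germs vanish at good points.

For (b), we first have a rough bound $\|t_N\|\leq e^{C\Re\sigma}$ on $\Re\sigma\geq\eta'T$. It holds for every $\eta'>0$ once $\eps$ is small, with $C$ independent of $\eta'$. Indeed, by \eqref{gevrey} the $\nu$-th summand above is at most $(e^{C\eps T-\vartheta\omega_j\Re\sigma})^\nu$. The other cases of (1) and rule (2) are immediate. In (3) the argument of $\Psi$ is small by the inductive hypothesis (b).

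Now take $\beta<\beta'<\ord t$. By (a) and the rough bound, $e^{\beta'\sigma}t_N$ is bounded on this half-plane. The maximum principle gives
\begin{equation}\label{schw2}
\|t_N(\sigma)\|\leq e^{(C+\beta')\eta'T}e^{-\beta'\Re\sigma}.
\end{equation}
Choosing $\eta'$ much smaller than $\eta$ proves (b).

Statement (c) for (1) follows from \eqref{gevrey}. It is preserved by (2) and (3), whose Lipschitz constants are at most $e^{CT}$.

The first part of \eqref{est} follows from (b) and (c). If $\hat t=0$, then (a) allows $\beta'=cN-C$ and $\eta'=1/2$ in \eqref{schw2}. Together with (c), this gives $\|t\|\leq e^{-N}$ and proves the claim.

\medskip\noindent\textbf{Step 4. A term with zero series is the zero germ.} Let $\hat t=0$ and fix $\eps$ as in \eqref{est}. We have $d\ell_1\neq0$ on $\widetilde M$ at $q^0$. Otherwise genericity would make $\ell_1$ constant on $U$, whereas $\ell_1(q^0)$ is a non-zero infinitesimal. Shrink $\widetilde M$, and $U$ with it, by imposing
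\[
d\ell_1\neq0,\qquad|\lambda_i-\omega_i\lambda_1|<\eps\lambda_1/2,\qquad|L_j'|<\eps\lambda_1/2 .
\]
After clearing denominators these are slow inequalities.

Apply Lemma \ref{connect}(ii) with $\ell=\ell_1$. By Step 1, $G(q^0)=e^{o(\Lambda)}$. Along the paths, $\lambda_1$ is constant, $\theta^2\geq G/C\geq e^{-o(\Lambda)}$, and the infinite slow coordinates are $o(\Lambda)$. So the paths consist of good points for almost all $k$. They end on a test curve $\gamma\subset U$ which can be reparametrised by $\lambda_1$. By \eqref{slow}, and because the $\lambda_i'$ are bounded on strips, $\gamma(\lambda_1)$ is good on strips.

The distinguished minor singles out coordinates which are local coordinates on $\widetilde M$. Perturb them along $\gamma$ by $ue^{-\lambda_1}$, where $u$ is a real vector with $|u|\leq1$, and solve for the other coordinates. The minor has modulus $e^{o(\Re\lambda_1)}$ by \eqref{slow}. The implicit function theorem therefore gives curves $\gamma_u$, holomorphic on strips and within $e^{-\Re\lambda_1/2}$ of $\gamma$, uniformly in $u$. They are still good, and their real tails lie in $U$.

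Thus $\|t\circ\gamma_u\|\leq\exp(-e^{\eps\Re\lambda_1})$ on a half-strip of width greater than $\pi/\eps$. By the Phragm\'en--Lindel\"of principle, $t\circ\gamma_u=0$. The $\gamma_u$ fill a neighbourhood in $U$ of a far point of $\gamma$. The good points of $U$ form an open set on which $t$ is analytic, and this set contains the tail of $\gamma$ and the paths. Hence $t=0$ near $q^0_k$ for almost all $k$.

\medskip\noindent\textbf{Step 5. Weierstrass preparation.} A scalar term with $\hat t\neq0$ can be written $cx^\alpha(1+t_1)$, with $c\in\F\setminus\{0\}$ and $\ord t_1>0$. By Steps 3 and 4, the scalar terms therefore form a field $\K$, which evaluation at $q^0$ embeds in $\R^*$. It is valued by $\ord$, with divisible value group and real closed residue field $\F$. It is Henselian, by rule (3) and the analytic implicit function theorem. Hence $\K$ is real closed.

Let $B_e$ be the Banach algebra of power series in $e$ variables with summable coefficients. Let $\Tt_e$ be the set of functions $f(\zeta)=t(\eta\zeta)$, where $t$ is a $B_e$-valued term and $\eta$ is a monomial of positive order. They are defined for finite $\zeta\in(\R^*)^e$, and there they and their derivatives are $O(e^{C\Lambda})$. Composition with a small linear map is an operator on $B_e$ which depends analytically on that map. So we may lower the order of $\eta$, separately in each variable, and make rational linear changes of $\zeta$. In particular $\Tt_e$ is a ring, and $\Tt_0=\K$. At finite points of $\K^e$ its elements take values in $\K$.

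The Taylor coefficients $f_I\in\K$ of $f$ satisfy $\ord f_I\geq c|I|-C$. If they all vanish, then $f=0$ by Steps 2 and 4. Call $f$ \emph{distinguished} of degree $D$ if all $\ord f_I\geq0$ and its reduction in $\F[\zeta]$ is monic of degree $D$ in $\zeta_e$. After one rational linear change, finitely many non-zero elements of $\Tt_e$ become distinguished up to factors in $\K\setminus\{0\}$.

Let $f$ be distinguished. Put $u_i=\eta\zeta_i$ for $i<e$ and $u_e=\eta^b\zeta_e$, where the integer $b$ exceeds the total degree of the reduction. If $\ord\eta>0$ is small enough, inspection of the Taylor coefficients gives
\[
\eta^{bD}f=u_e^D+t_1(u),\qquad t_1\text{ a $B_e$-valued term},\quad\ord t_1>0 .
\]
Division by $u_e^D+t_1$ in $B_e$ is given by a Neumann series, which is analytic in $t_1$. By rule (3), quotients and remainders are terms. Thus every element of $\Tt_e$ is congruent modulo $f$ to a polynomial in $\Tt_{e-1}[\zeta_e]$ of degree less than $D$. Dividing $u_e^D$, we also see that $f$ is a unit infinitely close to $1$ times a distinguished monic polynomial. By induction on $e$, as in R\"uckert's basis theorem, $\Tt_e$ is Noetherian.

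Finally take $e=a+m$. Choose a monomial $\varrho$ of small positive order, so that $p=p^0+\varrho\zeta$ with $\zeta$ infinitesimal. For every scalar admissible $f$, the function $f(p^0+\varrho\,\cdot)$ belongs to $\Tt_e$.

\medskip\noindent\textbf{Step 6. Proof of (A) and (B).} Let $M\ni p$ be a basic manifold of minimal dimension, with frame $X_i$, and let $g$ be scalar and admissible with $g(p)=0$. Then $X_ig(p)=0$, since otherwise $g$ would cut out a smaller basic manifold through $p$. So all iterated derivatives of $g$ along the frame vanish at $p$. The ideal which they generate in $\Tt_e$ is generated by those of order at most some $N$. For almost all $k$, these finitely many derivatives then solve a linear homogeneous first order system on $M$ near $p_k$, and they vanish at $p_k$. Hence $g=0$ near $p_k$ in $M$. This is (A).

For (B), let $\mathfrak m$ be the set of elements of $\R^*$ bounded by $e^{-c\Lambda'}$ for some real $c>0$. It is the maximal ideal of the valuation ring $\mathscr O$ of elements bounded by $e^{o(\Lambda')}$. The values of $\Tt_e$ lie in $\mathscr O$, and $\K\cap\mathfrak m=\{0\}$. It suffices to find $\zeta^1\equiv\zeta$ modulo $\mathfrak m$ at which no element of $\Tt_e$ takes a value in $\mathfrak m\setminus\{0\}$. We do so by induction on $e$.

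If no $f\neq0$ has $f(\zeta)\in\mathfrak m$, take $\zeta^1=\zeta$. Otherwise, by Step 5, we may assume that such an $f$ is a distinguished monic polynomial. Modify $\zeta_1,\dots,\zeta_{e-1}$ by the inductive hypothesis; then $f(\zeta)$ stays in $\mathfrak m$. Replace $f$ by its last $\zeta_e$-derivative whose value is in $\mathfrak m$. It is still distinguished up to a constant, and the value of its derivative is a unit of $\mathscr O$. So it has a real root $\zeta^1_e\equiv\zeta_e$. By division, the values of $\Tt_e$ at $\zeta^1$ are algebraic over the field generated by the values of $\Tt_{e-1}$. The valuation is trivial on that field, hence on its algebraic extensions. This proves (B).

\medskip\noindent\textbf{Step 7. Proof of (C).} We first show the following. Given finitely many elements of $\Tt_e$ and a finite $\zeta$, there are $\zeta^1\in\K^e$ and, for almost all $k$, uniformly bounded paths from $\zeta_k$ to $\zeta^1_k$ along which these elements have constant sign.

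Add to the list a real polynomial $R^2-|\zeta|^2$ which is positive at $\zeta$. By Step 5, we may assume that the elements are monic polynomials in $\zeta_e$. By cylindrical decomposition \cite[Section 5.1]{BPR}, there are finitely many polynomials in their coefficients with the following property. Along any path where these have constant sign, the real roots vary continuously and keep their order and multiplicities. By induction on $e$, move $(\zeta_1,\dots,\zeta_{e-1})$ into $\K^{e-1}$ along such paths. Let $\zeta_e$ follow its root, or stay in its interval between two roots and end at the midpoint. The end point is in $\K^e$ because $\K$ is real closed.

Now let $p\in M$ with $\dim M\leq1$, and apply this to the functions defining $M$. We obtain a term $p^1=p^0+\varrho\zeta^1\in M$, joined to $p$ in $M$ by paths of infinitesimal diameter. The equations of $M$ at $p^1$ are terms with value $0$, so they are zero germs. Thus $p^1$ is a germ of a map from $M'$ to $M$. The differential of $p^0$ has a maximal minor in $\F\setminus\{0\}$, while that of $p^1-p^0$ has positive order. So $p^1$ is an immersion, and $\dim M'\leq1$.

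Append the constants of $p^1$ as in Step 2. By the inductive hypothesis (C), the extended point $q^0$ lies on a test curve $\gamma_0$, which we reparametrise by $\lambda_1$. Let $\F_1$ be generated by $\F_0$ and these constants. It is a differential subfield of the strip field of $\gamma_0$. The scalar terms with constants in $\F_1$ form a differential field $\K_1$, which contains $f(p^1)$ for every scalar admissible $f$.

Along $\gamma_0$ we have $\lambda_i/\lambda_1\to\omega_i$ and $L_j'/\lambda_1\to0$. By \eqref{slow}, $\gamma_0$ is therefore $\eps$-good on strips, for every $\eps$ and every element of $\K_1$. A non-zero element $cx^\alpha(1+t_1)$ of $\K_1$ is then holomorphic and zero-free on strips by \eqref{est}. Its logarithmic derivative
\[
c'/c-\alpha\cdot\lambda'+t_1'/(1+t_1)
\]
is bounded on strips. So $\K_1$ is a strip field, and $\gamma=p^1\circ\gamma_0$ is a test curve on which $p^1$ lies.

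A tail of $\gamma$ is a properly embedded ray in the one-dimensional manifold $M$, and $L_1$ increases to infinity along it. The short paths from $p^1_k$ to $p_k$ cannot leave this ray. Hence $p$ lies on $\gamma$, and Proposition \ref{ABC} is proved. \qed

\section{Finiteness of the deformation classes}

Say that two Willmore immersions of $\Sigma$ are \emph{equivalent} if, after reparametrisation, they are joined by a $C^\infty$-continuous path of Willmore immersions. Theorem \ref{A} can be restated as follows.

\begin{theorem}
Let $n\geq3$ and let $\Sigma$ be a closed connected orientable surface. Every sequence of Willmore immersions $\Ph_k:\Sigma\to\R^n$ of bounded energy has a subsequence whose members are all equivalent.
\end{theorem}

\begin{proof}
\textbf{Step 1. The unknowns.} Apply Proposition \ref{decomp} and Theorem \ref{decay}. Moving a length $T$ from each end of each neck into $S$ multiplies the constant of Theorem \ref{decay} by $e^{-\kappa T}$. Also $C^1(S^1)\subset\mathscr W$. For $T$ large, $V(T_{k,j}\Ph_k)$ is therefore the solution given by Proposition \ref{neck} for some real $D_{k,j}$ with $\|D_{k,j}\|\leq\delta_0/2$. Let $\varphi_j=(\varphi_j^-,\varphi_j^+)$ be the function of that proposition for the degree $d_j$.

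Let $\vec u_k:S\to\R^n$ be $\Ph_k$ normalised on each component, so that $\vec u_k$ converges smoothly to an immersion. On the two collars of $Z_j$ use the coordinates $\sigma=s\mp L_j$, and define $V$ there by \eqref{V} with $\sigma$ in place of $s$. The normalisations determine similarities $T^\pm_{k,j}$ with
\[
T^\pm_{k,j}\vec u_k=e^{\mp d_jL_{k,j}}\,T_{k,j}\Ph_k
\]
on these collars. The right-hand side is close to $\Pd_{d_j}$. So, after extraction, the $T_{k,j}^\pm$ converge to similarities, and $c_{k,j}=\Pi_0D_{k,j}$ converges as well. Thus
\[
X_k=(\vec u_k,y_k,T^\pm_{k,j},c_{k,j})\longrightarrow X_\infty
\]
in the product of $H^6(S,\R^n)$ with a finite-dimensional analytic manifold.

\textbf{Step 2. Reduction to finite dimension.} For $X=(\vec u,y,T_j^\pm,c_j)$ near $X_\infty$, put
\[
D_j(X)=\Pi_-V(T_j^-\vec u)|_{\sigma=0}+\Pi_+V(T_j^+\vec u)|_{\sigma=0}+c_j .
\]
This is an analytic map into $\mathscr W$, even for the $H^5$ norm of $\vec u$, and $D_j(X_k)=D_{k,j}$. The pairs $(X_k,L_k)$ solve
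\begin{equation}\label{match}
\left\{\begin{aligned}
&\vec u\text{ satisfies \eqref{EL} on }(S,J_y),\\
&V^1(T_j^\pm\vec u)=\varphi_j^\pm(L_j)\big(D_j(X)\big)\quad\text{on }\{1\leq|\sigma|\leq2\}.
\end{aligned}\right.
\end{equation}
We read the first equation in $H^2$ and the second in $H^6$. The system has the form $\mathscr F(X,\varphi_1(L_1),\dots,\varphi_m(L_m))=0$, with $\mathscr F$ analytic near $(X_\infty,\varphi(\infty))$.

The sets $\{1\leq|\sigma|\leq2\}$ form a neighbourhood of $\partial S$. In the variable $\vec u$, the differential of $\mathscr F$ consists of a fourth order elliptic operator and of the restriction to this neighbourhood, up to invertible factors and a compact operator coming from the $D_j$. By interior elliptic estimates, $\partial_X\mathscr F$ has finite-dimensional kernel and closed range. Both are complemented, since we work in Hilbert spaces.

Solving the projection of \eqref{match} onto the range, we obtain $X=X(\xi,\varphi(L))$. Here $X(\cdot,\cdot)$ is analytic, and $\xi$ is the component of $X-X_\infty$ along the kernel, in a chart. By Proposition \ref{neck}, $X$ is an admissible function of $(\xi,L)$, and \eqref{match} becomes an admissible equation. It is satisfied by a sequence $(\xi_k,L_k)$ with $\xi_k\to0$.

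We add two more equations, both satisfied by this sequence. The first says that $\vec u$ is conformal for $J_y$. For the second, attach to $Z_j$ the transition similarity
\[
(T_j^+)^{-1}\circ e^{-2d_jL_j}\circ T_j^- .
\]
We require that the product of the transitions along each cycle of the graph of components and necks be the identity. It is enough to take finitely many cycles generating the fundamental group of the graph. These conditions become admissible after multiplication by powers of the $e^{-L_j}$.

By Theorem \ref{finite}, infinitely many $(\xi_k,L_k)$ lie on one connected analytic manifold on which all these equations hold.

\textbf{Step 3. Back to immersions.} Take a point $(\xi,L)$ of this manifold, and let $V_j$ be the solution of Proposition \ref{neck} with data $D_j(X)$. It is real analytic inside $Z_j$, since it solves an analytic elliptic system. By interior estimates it is small in $C^1$ on $|s|\leq L_j-1$, provided $\delta_0$ was chosen small. So $\Pd_{d_j}+e^{d_js}V_j^1$ is an immersion there. By \eqref{match}, it agrees with $\vec u$ on both overlaps up to similarities. Hence it is conformal and Willmore on an open set, and therefore on all of $|s|\leq L_j-1$ by analyticity.

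By the condition on cycles, the pieces fit together into a conformal Willmore immersion of $\Sigma(y,L)$ into $\R^n$. Along a path of parameters, identify the surfaces $\Sigma(y,L)$ with $\Sigma$ by stretching the necks. By Proposition \ref{neck} and elliptic regularity, the immersions then vary continuously in $C^\infty$. At $(\xi_k,L_k)$ we recover $\Ph_k$, up to a reparametrisation and a similarity. The group of orientation preserving similarities is connected, so these $\Ph_k$ are all equivalent.
\end{proof}

\end{document}
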